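\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\ep}{\varepsilon}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\mt}{\mathcal{T}}
\numberwithin{equation}{section}

\begin{document}
\title[Potts models on random planar lattices]{On the absence of first-order transitions on random planar lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations, and a heuristic based on Euler's formula, have suggested that the first-order transition of the planar Potts model survives on the Poisson--Delaunay triangulation. We prove that it does not. For every $q\ge 1$ and every temperature, the free and wired random-cluster measures on this lattice coincide, and there is no latent heat. The same holds on the Poisson--Voronoi graph and on the uniform infinite planar triangulation and its dual. These results follow from a quantitative Aizenman--Wehr theorem that is valid on all planar graphs, with no assumption on symmetry, degrees or volume growth. Its proof combines a method of Chatterjee with the planar separator theorem.
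\end{abstract}

\maketitle

\section{Introduction}
Let $G=(V,E)$ be a finite graph. All graphs in this paper are simple. Fix a real number $q\ge 1$, and attach a weight $v_e\in[0,\infty)$ to each edge $e$. A configuration is a subset $\omega$ of $E$. Its elements are called open edges, and $\omega_e$ denotes the indicator that $e$ is open. For $W\subseteq V$, let $k_W(\omega)$ be the number of connected components of $(V,\omega)$ after the vertices of $W$ have been merged into one. The random-cluster model on $G$, wired on $W$, is the probability measure
\[
\phi^W(\omega):=\frac{1}{Z_W}\,q^{k_W(\omega)}\prod_{e\in\omega}v_e,
\]
where $Z_W$ is the normalizing constant. The measure $\phi^\emptyset$ is called free. We write $\phi(f)$ for the expectation of $f$ under $\phi$. If $q$ is an integer and all weights equal $v=e^\beta-1$, then $Z_\emptyset$ is the partition function of the $q$-state Potts model at inverse temperature $\beta$, and the two spins at the ends of $e$ agree with probability $(1+1/v)\phi^\emptyset(\omega_e)$. Up to a smooth factor, the density of open edges is therefore the energy of the Potts model.

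Now allow $G$ to be infinite, but locally finite. Given an edge $e$ and an integer $r\ge 1$, consider the finite graph formed by the edges that have an endpoint at distance less than $r$ from $e$. Let $\phi^0_{r,e}$ be the free measure on this graph, and let $\phi^1_{r,e}$ be the measure wired on the vertices at distance exactly $r$ from $e$. The number
\[
\delta_r(e):=\phi^1_{r,e}(\omega_e)-\phi^0_{r,e}(\omega_e)
\]
is the largest effect that a boundary condition at distance $r$ can have on $e$. If $G$ is connected, the two measures converge as $r\to\infty$ to limits $\phi^0_G$ and $\phi^1_G$ that do not depend on $e$, and $\delta_r(e)$ decreases to $\delta_\infty(e):=\phi^1_G(\omega_e)-\phi^0_G(\omega_e)$. A first-order transition is a value of the weights at which $\phi_G^0\ne\phi_G^1$. On $\zz^2$ with constant weights there is such a transition for every $q>4$, and the energy jumps there \cite{dghmt}.

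Imry and Ma \cite{im} and Hui and Berker \cite{hb} argued that quenched disorder removes first-order transitions in two dimensions. For independent random couplings on $\zz^2$, this is a theorem of Aizenman and Wehr \cite{aw}. Chatterjee \cite{cha} gave the first quantitative form of their theorem, for the random field Ising model, and Dario, Harel and Peled \cite{dhp} did so for general spin systems on $\zz^2$ with Gaussian disorder. For recent work on other models on $\zz^2$, see \cite{achp, round}.

The picture is different when the couplings are constant and the lattice itself is random. The standard example is the Delaunay triangulation of a homogeneous Poisson process in $\rr^2$, whose planar dual is the Poisson--Voronoi graph. Janke and Villanova \cite{jv} simulated the eight-state Potts model on this triangulation and found that the transition remained of first order. Barghathi and Vojta \cite{bv} proposed an explanation. By Euler's formula, the average degree in a large region differs from $6$ only by a boundary term. The disorder is thus much weaker than independent disorder, and they concluded that first-order transitions can survive on such lattices in the plane. On the other hand, simulations on uniform random planar maps indicate that the transition is rounded there \cite{bjj, jj}. I am not aware of a rigorous result that decides either case. The usual convexity argument gives $\phi^0_G=\phi^1_G$ outside a countable set of temperatures, and so it says nothing at the transition.

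The theorem below decides both cases. In the first, the answer is the opposite of the predicted one. By the uniform infinite planar triangulation (UIPT) we mean the local limit of uniform rooted simple triangulations of the sphere, constructed by Angel and Schramm \cite{as}. A typical edge means the root edge for the UIPT and its dual. For the two Poisson graphs it means an edge chosen according to the Palm law of the edge midpoints.

\begin{thm}\label{mainthm}
Let $G$ be the Poisson--Delaunay triangulation, the UIPT, or the planar dual of either. Take any $q\ge 1$ and $v>0$, and give every edge the weight $v$. Then $\phi^0_G=\phi^1_G$ almost surely. Moreover, the probability that a typical edge is open, averaged over $G$, is a continuous function of $v$. In particular, the Potts model on $G$ has no latent heat for any $q$.
\end{thm}

Theorem \ref{mainthm} is deduced from an inequality that holds on every planar graph. Call a set of edges a \emph{switch} if it is a single edge, or if it consists of the three edges at a vertex of degree three. Fix $\rho,\kappa\in(0,1)$. We say that a finite graph \emph{carries random switches} if its weights have the following form. There are pairwise disjoint switches $S_i$, $i\in I$, and each edge $e$ of a switch has two possible weights, satisfying
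\[
\kappa\le v_e^+\le 1/\kappa,\qquad 0\le v_e^-\le(1-\kappa)v_e^+.
\]
There are i.i.d.~Bernoulli$(\rho)$ variables $\ep_i$, $i\in I$. The edges of $S_i$ have the weights $v_e^+$ if $\ep_i=1$, in which case the switch is on, and $v_e^-$ if $\ep_i=0$. All other edges have arbitrary deterministic weights.

\begin{thm}\label{genthm}
Let $G=(V,E)$ be a finite planar graph that carries random switches. Then for every integer $r\ge 3$,
\[
\frac{1}{|V|}\sum_{i\in I}\sum_{e\in S_i}\ee\bigl(\ep_i\,\delta_r(e)\bigr)\le\frac{C}{\sqrt{\log\log r}},
\]
where $C$ depends only on $q$, $\rho$ and $\kappa$.
\end{thm}

The average over the graph cannot be dropped. For instance, on the $3$-regular tree with $q>1$ and large weights, $\delta_\infty(e)>0$ for every $e$. Theorem~\ref{genthm} also extends the Aizenman--Wehr theorem for the random-bond Potts model from $\zz^2$ to all local limits of finite planar graphs, in the sense of Benjamini and Schramm \cite{bs}.

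\begin{cor}\label{bondcor}
Let $G$ be a Benjamini--Schramm limit of finite planar graphs. Give its edges i.i.d.~weights whose law on $[0,\infty)$ is not a point mass. Then $\phi^0_G=\phi^1_G$ almost surely, for every $q\ge 1$.
\end{cor}

Two things are not proved here. First, Theorem \ref{mainthm} excludes latent heat and the coexistence of distinct free and wired phases, but it does not show that the spontaneous magnetization vanishes at the critical point. Second, the rate in Theorem \ref{genthm} is unlikely to be sharp. It is so slow that there is no conflict with \cite{jv}: a transition that is eventually rounded may look first order at every size that can be simulated.

\section{Sketch of the proof}
The obstacle found by Barghathi and Vojta is a real one. A region of a triangulation with $n$ vertices has $3n$ edges, up to a boundary term. For large $q$, the disordered and ordered phases in the region have weights roughly $q^n$ and $v^{3n}$, and when $v^3=q$ the fluctuations of $n$ cancel in their ratio. Nor can one use the intensity of the Poisson process as a random field, because changing the intensity merely rescales the lattice.

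We look for the disorder elsewhere. Suppose that three Poisson points form a nearly equilateral triangle with no other point nearby. A fourth point near the center then becomes a vertex of degree three, and nothing else in the triangulation changes. This adds one vertex and three edges, so Euler's formula does not notice it. But it only adds edges, and so it always favors the wired boundary condition over the free one. Such triangles have positive density. Given everything else, the indicators that their centers are present are independent. So the Delaunay triangulation carries random switches, with $v_e^-=0$. Uniform triangulations contain switches of the same kind. Isolating independent local modifications in this way is familiar from enhancement arguments \cite{ag} and from pattern theorems for maps \cite{bgr}.

To prove Theorem \ref{genthm}, take a planar graph with $n$ vertices and a small wired set $W$, and regard
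\[
\Phi:=\log Z_W-\log Z_\emptyset
\]
as a function of the bits $\ep_i$. The effect on $\Phi$ of turning on one switch is at least a constant times the influence of the boundary condition on its edges. On the other hand, the total effect of all switches inside a set of edges is at most a constant times the number of vertices through which the set is attached to the rest of the graph.

Suppose that the edges can be divided into blocks of size $m$, each attached through about $\sqrt m$ vertices. In one block, raise the mean of every bit by about $h=K/\sqrt m$. The expected value of $\Phi$ changes by $O(\sqrt m)$. If the change were close to its linear approximation, the average influence in the block would be $O(1/K)$. The difficulty is that $K$ must be large, and then there is no obvious reason for the linear approximation to be good.

Here we use the idea of Chatterjee \cite{cha}. The higher Taylor coefficients are Fourier coefficients of $\Phi$, and the Poincar\'e inequality bounds the sum of their squares by $Cn$. Sort the coefficients according to the size of the smallest block that contains their indices. Among many sizes there must be one, $m$, that carries very little of this sum. At that size the Taylor remainder has two parts. One has small Fourier mass, and the other comes from much smaller blocks and so has few terms. Both are small by the Cauchy--Schwarz inequality.

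In \cite{cha} the blocks are squares and the disorder is Gaussian. But the argument needs neither the shape of the blocks nor any symmetry, only that their boundaries have size $O(\sqrt m)$ on average. The planar separator theorem provides such blocks in every planar graph, at every size. This is what allows us to go beyond the ergodic-theoretic setting of \cite{aw}.

Theorem \ref{genthm} shows that $\delta_\infty$ vanishes on the switches that are on. In a triangulation, two edges of a common face have strictly positive covariance when $q>1$, and a covariance inequality then carries the conclusion from a single edge to all edges.

\section{Proof details}
Below, $C$ and $c$ denote positive constants that depend only on $q$, $\rho$ and $\kappa$ unless stated otherwise, and that may differ from one occurrence to the next.

We need two known results. The first is the Fourier expansion for biased bits. Let $(\ep_i)_{i\in I}$ be finitely many i.i.d.~Bernoulli$(\rho)$ variables. Put $\sigma:=\sqrt{\rho(1-\rho)}$ and $\chi_S:=\prod_{i\in S}(\ep_i-\rho)/\sigma$ for $S\subseteq I$. For $F:\{0,1\}^I\to\rr$, let $\hat F(S):=\ee(F\chi_S)$, and let $D_iF$ be the value of $F$ with $\ep_i$ set to $1$ minus its value with $\ep_i$ set to $0$.

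\begin{thm}[{\cite[Section 8.4]{od}}]\label{fourier}
We have $F=\sum_S\hat F(S)\chi_S$ and $\hat F(\{i\})=\sigma\,\ee(D_iF)$. Furthermore,
\[
\sum_{S\ne\emptyset}\hat F(S)^2=\var(F)\le\sigma^2\sum_{i\in I}\ee\bigl((D_iF)^2\bigr).
\]
\end{thm}

The second result divides a planar graph into blocks. For a set $B$ of edges, let $\partial B$ be the set of vertices that are incident both to an edge in $B$ and to an edge outside $B$.

\begin{thm}[\cite{lt}, {\cite[Lemma 1]{fre}}]\label{division}
There is a universal constant $C_0$ with the following property. For every planar graph with $n$ vertices and every integer $m\ge 1$, the edges can be partitioned into sets $B$, each having at most $m$ edges, such that
\[
\sum_B|\partial B|\le\frac{C_0n}{\sqrt m}.
\]
\end{thm}

This is obtained by applying the separator theorem of \cite{lt} repeatedly. A split of a piece with $b$ edges creates $O(\sqrt b)$ boundary vertices, and the total is dominated by the last splits. In \cite{fre} the size of a piece is measured by its number of vertices. This makes no difference, since a planar graph with $k$ vertices has at most $3k$ edges.

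We also use the following standard properties of the random-cluster model with $q\ge 1$; see \cite[Chapters 3 and 4]{gri}. Conditioning on the states of some edges gives a random-cluster model on the remaining edges, with an induced wiring. Each of these measures satisfies the FKG inequality, and is stochastically increasing in the wiring and in the weights. Given all other edges, $e$ is open with probability between $v_e/(v_e+q)$ and $v_e/(v_e+1)$. We call the last property finite energy. It follows that if $f$ and $g$ are increasing functions and $U$ is a set of edges, then both terms on the right side of
\begin{equation}\label{totalcov}
\cov(f,g)=\phi\bigl(\cov(f,g\mid\omega_U)\bigr)+\cov\bigl(\phi(f\mid\omega_U),\phi(g\mid\omega_U)\bigr)
\end{equation}
are nonnegative. Here $\phi$ is any finite random-cluster measure and $\omega_U$ is the restriction of $\omega$ to $U$.

Most of the work for Theorem \ref{genthm} goes into the next lemma.

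\begin{lmm}\label{mainlmm}
Let $H$ be a planar graph with at most $n$ vertices that carries random switches. Let $M\ge 3$, and let $W$ be a set of at most $C_0n/\sqrt M$ vertices. Then
\[
\sum_{i\in I}\sum_{e\in S_i}\ee\Bigl(\ep_i\bigl(\phi^W(\omega_e)-\phi^\emptyset(\omega_e)\bigr)\Bigr)\le\frac{Cn}{\sqrt{\log\log M}}.
\]
\end{lmm}

We prove it in four steps. The first is the argument of \cite{cha}, rewritten for bits and for arbitrary families of blocks. For $B\subseteq I$, let $\osc_B(F)$ be the maximum of $|F(x)-F(y)|$ over all $x,y\in\{0,1\}^I$ that agree outside $B$.

\begin{lmm}\label{scalestep}
Let $|I|\le n$, $A\ge 1$ and $M\ge 3$. Suppose that $|D_iF|\le A$ for all $i$. Suppose also that for each integer $1\le m\le M$ there is a family $\mb_m$ of disjoint subsets of $I$, each with at most $m$ elements, such that at most $An/\sqrt m$ indices are not covered by $\mb_m$, and
\[
\sum_{B\in\mb_m}\osc_B(F)\le\frac{An}{\sqrt m}.
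\]
Then
\[
\sum_{i\in I}\ee(D_iF)\le\frac{Cn}{\sqrt{\log\log M}},
\]
where $C$ depends only on $A$ and $\rho$.
\end{lmm}

\begin{proof}
The left side is at most $An$, so we may assume that $M$ is large. Let
\[
\lambda:=\lceil\log M\rceil,\qquad J:=\Bigl\lfloor\frac{\log M}{\log\lambda}\Bigr\rfloor,\qquad m_j:=\lambda^j\quad(1\le j\le J).
\]
For $S\subseteq I$ with $|S|\ge 2$, let $\ell(S)$ be the least $j\in\{1,\ldots,J\}$ such that $S$ is contained in a member of $\mb_{m_j}$. Put $\ell(S):=\infty$ if there is no such $j$. By Theorem \ref{fourier},
\begin{equation}\label{budget}
\sum_{S\ne\emptyset}\hat F(S)^2\le A^2n.
\end{equation}
Hence we can fix $j\in\{1,\ldots,J\}$ such that
\begin{equation}\label{goodscale}
\sum_{S:\,\ell(S)=j}\hat F(S)^2\le\frac{A^2n}{J}.
\end{equation}
Set
\[
m:=m_j,\qquad K:=\sqrt{\tfrac12\log\log M},\qquad h:=\frac{K}{\sqrt m}.
\]
Since $m\ge\log M$ and $M$ is large, $\rho+\sigma h\le 1$.

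Take $B\in\mb_m$, and change the mean of $\ep_i$ to $\rho+\sigma h$ for each $i\in B$. The expected value of $\chi_S$ becomes $h^{|S|}$ if $S\subseteq B$, and is zero otherwise. The old and new bits can be coupled so that they agree outside $B$. Therefore
\[
\biggl|\sum_{\emptyset\ne S\subseteq B}\hat F(S)h^{|S|}\biggr|\le\osc_B(F).
\]
Let $I'$ be the union of the members of $\mb_m$. Let $\mathcal S$ be the family of sets with at least two elements that are contained in a member of $\mb_m$. Summing over $B$ gives
\begin{equation}\label{taylor}
h\sum_{i\in I'}\hat F(\{i\})\le\frac{An}{\sqrt m}+\sum_{S\in\mathcal S}|\hat F(S)|h^{|S|}.
\end{equation}
Every $S\in\mathcal S$ has $\ell(S)\le j$. We treat the cases $\ell(S)=j$ and $\ell(S)<j$ separately.

For $B\in\mb_m$ we have $(1+h^2)^{|B|}-1\le|B|h^2e^{K^2}$. Thus the sum of $h^{2|S|}$ over $\mathcal S$ is at most $nh^2e^{K^2}$. By \eqref{goodscale} and the Cauchy--Schwarz inequality,
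\begin{equation}\label{part1}
\sum_{S\in\mathcal S,\ \ell(S)=j}|\hat F(S)|h^{|S|}\le\frac{Anhe^{K^2/2}}{\sqrt J}.
\end{equation}
Next, if $k<j$ and $B\in\mb_{m_k}$, then
\[
\sum_{S\subseteq B,\ |S|\ge 2}h^{2|S|}\le\sum_{s\ge 2}\frac{(|B|h^2)^s}{s!}\le|B|\,m_kh^4e^{K^2}.
\]
Sum this over $B$ and $k$, and use $\sum_{k<j}m_k\le 2m/\lambda$. This shows that the sum of $h^{2|S|}$ over all $S$ with $\ell(S)<j$ is at most $2nh^2K^2e^{K^2}/\lambda$. By \eqref{budget} and the Cauchy--Schwarz inequality,
\begin{equation}\label{part2}
\sum_{S:\,\ell(S)<j}|\hat F(S)|h^{|S|}\le AnhKe^{K^2/2}\sqrt{2/\lambda}.
\end{equation}
Insert \eqref{part1} and \eqref{part2} into \eqref{taylor}, and divide by $h$. Since $e^{K^2/2}=(\log M)^{1/4}$ and $J\ge c\log M/\log\log M$, we get
\[
\sigma\sum_{i\in I'}\ee(D_iF)\le\frac{An}{K}+\frac{Cn\sqrt{\log\log M}}{(\log M)^{1/4}}.
\]
The indices outside $I'$ contribute at most $A^2n/\sqrt m\le A^2n/\sqrt{\log M}$ to the sum of the $\ee(D_iF)$. The lemma follows.
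\end{proof}

For the remaining three steps, fix a finite graph $H$ and a set $W$ of vertices, and let $\Phi:=\log Z_W-\log Z_\emptyset$. The second step bounds the effect of a block on $\Phi$. The bound counts boundary vertices and not boundary edges, which is why large degrees cause no trouble.

\begin{lmm}\label{surfacestep}
Let $B$ be a set of edges. Let $X_B$ be the union of $\partial B$ and the set of vertices of $W$ that are incident to $B$. An arbitrary change of the weights in $B$ changes $\Phi$ by at most $2|X_B|\log q$.
\end{lmm}

\begin{proof}
Write a configuration as $\omega'\cup\omega''$, where $\omega'\subseteq B$ and $\omega''\cap B=\emptyset$. Let $d(\omega'):=k_\emptyset(\emptyset)-k_\emptyset(\omega')$. Among the vertices incident to $B$, the edges of $\omega''$ and the wiring can identify only vertices of $X_B$. Hence, for $Y=W$ and for $Y=\emptyset$,
\[
d(\omega')-|X_B|\le k_Y(\omega'')-k_Y(\omega'\cup\omega'')\le d(\omega').
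\]
Let $Z_Y''$ be the value of $Z_Y$ when all weights in $B$ are set to zero, and let
\[
Z':=\sum_{\omega'\subseteq B}q^{-d(\omega')}\prod_{e\in\omega'}v_e.
\]
Then $Z'Z_Y''\le Z_Y\le q^{|X_B|}Z'Z_Y''$. So $\Phi$ is within $|X_B|\log q$ of $\log Z_W''-\log Z_\emptyset''$, and this number does not depend on the weights in $B$.
\end{proof}

The third step transfers boundary influence from an edge to any increasing function that is correlated with it.

\begin{lmm}\label{transferstep}
Let $f$ be an increasing function and let $e$ be an edge with $v_e>0$. Then
\[
\phi^W(f)-\phi^\emptyset(f)\ge 4\,\cov(f,\omega_e)\bigl(\phi^W(\omega_e)-\phi^\emptyset(\omega_e)\bigr),
\]
where the covariance is taken under $\phi^\emptyset$.
\end{lmm}

\begin{proof}
We may assume that $W\ne\emptyset$. Then $k_W-k_\emptyset$ equals one minus the number of components that meet $W$, which is an increasing function of $\omega$. So the density $R$ of $\phi^W$ with respect to $\phi^\emptyset$ is increasing, and $\phi^W(g)-\phi^\emptyset(g)=\cov(g,R)$ for every $g$. By \eqref{totalcov} with $U=\{e\}$,
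\[
\cov(f,R)\ge\cov\bigl(\phi^\emptyset(f\mid\omega_e),\phi^\emptyset(R\mid\omega_e)\bigr)=\frac{\cov(f,\omega_e)\,\cov(R,\omega_e)}{\var(\omega_e)}.
\]
The two covariances on the right are nonnegative, and $\var(\omega_e)\le 1/4$.
\end{proof}

The fourth step relates the derivative of $\Phi$ in a bit to the boundary influence.

\begin{lmm}\label{derivstep}
Suppose that $H$ carries random switches. Then for all $i\in I$ and $e\in S_i$,
\[
D_i\Phi\ge c\,\ep_i\bigl(\phi^W(\omega_e)-\phi^\emptyset(\omega_e)\bigr).
\]
\end{lmm}

\begin{proof}
Since $D_i\Phi$ does not depend on $\ep_i$ and the difference on the right is nonnegative, it is enough to consider $\ep_i=1$. Let
\[
g(\omega):=\prod_{e'\in S_i\cap\omega}\frac{v_{e'}^-}{v_{e'}^+}.
\]
This is a decreasing function with values in $[0,1]$. Turning off $S_i$ multiplies $Z_W$ by $\phi^W(g)$ and $Z_\emptyset$ by $\phi^\emptyset(g)$. As $0<\phi^W(g)\le\phi^\emptyset(g)\le 1$,
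\[
D_i\Phi=\log\phi^\emptyset(g)-\log\phi^W(g)\ge\phi^\emptyset(g)-\phi^W(g).
\]
By Lemma \ref{transferstep} with $f=1-g$, it remains to show that $\cov(f,\omega_e)\ge c$ under $\phi^\emptyset$. Apply \eqref{totalcov} with $U=S_i\setminus\{e\}$, and keep only the contribution of the event that all edges of $U$ are closed. On this event $f=(1-v_e^-/v_e^+)\omega_e$, and $1-v_e^-/v_e^+\ge\kappa$. By finite energy, the probability of the event and the conditional variance of $\omega_e$ are both at least $c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlmm}]
We check that $F=\Phi$ satisfies the hypotheses of Lemma~\ref{scalestep}, with $3n$ in place of $n$. There are at most $3n$ edges, so $|I|\le 3n$. A switch has at most four vertices, so $|D_i\Phi|\le 8\log q$ by Lemma \ref{surfacestep}.

Given $m\le M$, partition the edges as in Theorem \ref{division}. For each block $B$ let $I_B:=\{i:S_i\subseteq B\}$, and let $\mb_m$ be the family of these sets. They are disjoint, and each has at most $m$ elements. A switch that is not contained in a block consists of the three edges at a vertex that lies in some $\partial B$, and different switches give different vertices. So at most $C_0n/\sqrt m$ indices are not covered. A vertex of $X_B\setminus\partial B$ lies in $W$ and is incident to no block other than $B$. By Lemma \ref{surfacestep}, therefore,
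\[
\sum_B\osc_{I_B}(\Phi)\le 2\log q\,\Bigl(\sum_B|\partial B|+|W|\Bigr)\le\frac{4C_0n\log q}{\sqrt m}.
\]
Lemma \ref{scalestep} now gives $\sum_i\ee(D_i\Phi)\le Cn/\sqrt{\log\log M}$. Combine this with Lemma~\ref{derivstep} and the fact that $|S_i|\le 3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genthm}]
Let $n:=|V|$. Apply Theorem \ref{division} with $m=r$, and split each block into its connected components. This does not change the sum of the boundary sizes. We obtain a partition of $E$ into connected sets $U$ with at most $r$ edges each, such that $\sum_U|\partial U|\le C_0n/\sqrt r$. As above, at most $C_0n/\sqrt r$ switches are not contained in a single $U$. Their total contribution to the sum in the theorem is at most $3C_0n/\sqrt r$. We condition on their bits and regard their weights as deterministic.

Let $H$ be the disjoint union of the graphs formed by the sets $U$, and let $W$ be the union of the copies of the sets $\partial U$. Then $H$ is planar, it has at most $(1+C_0)n$ vertices, and $|W|\le C_0n/\sqrt r$. The remaining switches are switches of $H$. On $H$, the measure $\phi^\emptyset$ is the product of the free measures on the sets $U$, and $\phi^W$ is the product of the measures on the sets $U$ wired on $\partial U$.

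If $e\in U$, then all vertices of $U$ are at distance less than $r$ from $e$ in $G$. Under $\phi^0_{r,e}$ or $\phi^1_{r,e}$, the wiring induced on $U$ by the other edges and the boundary condition can therefore merge only vertices of $\partial U$. Consequently
\[
\delta_r(e)\le\phi^W(\omega_e)-\phi^\emptyset(\omega_e),
\]
where the left side refers to $G$ and the right side to $H$. Lemma \ref{mainlmm} with $M=r$ finishes the proof.
\end{proof}

In the applications we use two more standard facts. First, $\phi^1_G$ stochastically dominates $\phi^0_G$, so the two are equal if $\delta_\infty(e)=0$ for every $e$. Second, in a local limit of uniformly rooted finite graphs, a property that holds almost surely at the root holds almost surely everywhere \cite[Lemma 2.3]{al}. All assertions are trivial for $q=1$, so we take $q>1$ from now on.

\begin{proof}[Proof of Corollary \ref{bondcor}]
Let $\nu$ be the law of the weights. Choose $0\le a<b<b'$ such that $\gamma:=\min\{\nu([0,a]),\nu([b,b'])\}>0$. Let $\nu^-$ and $\nu^+$ be $\nu$ conditioned on $[0,a]$ and on $[b,b']$. Then $\nu-\gamma\nu^--\gamma\nu^+$ is a nonnegative measure, so the weights can be sampled as follows. Independently, each edge is declared a switch with probability $2\gamma$. A switch draws $v_e^-$ from $\nu^-$ and $v_e^+$ from $\nu^+$, and chooses between them by a fair bit. The other edges draw their weights from the normalized remainder of $\nu$.

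Apply Theorem \ref{genthm} to each of the finite graphs that converge to $G$, conditionally on everything except the bits. Passing to the limit by Fatou's lemma gives
\[
\ee\biggl(\sum_{e\ni o}1_{\{e\text{ is a switch that is on}\}}\,\delta_r(e)\biggr)\le\frac{C}{\sqrt{\log\log r}},
\]
where $o$ is the root of $G$ and $C$ depends on $q$ and $\nu$. Hence, almost surely, $\delta_\infty(e)=0$ for every edge $e$ at the root that is a switch and is on.

For $s\in\{0,1\}$, let $\pi^s_r$ be the probability under $\phi^s_{r,e}$, given that $e$ is closed, that the ends of $e$ are connected, counting connections through the wiring. The odds that $e$ is open under $\phi^s_{r,e}$ are $v_e(\pi^s_r+(1-\pi_r^s)/q)$. So when $v_e>0$, we have $\delta_\infty(e)=0$ if and only if $\pi^1_r-\pi^0_r\to 0$. The latter event does not depend on the variables attached to $e$. Given $G$, it is thus independent of the event that $e$ is a switch and is on, which has probability $\gamma$. It follows that almost surely $\delta_\infty(e)=0$ for all edges at the root, and hence for all edges.
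\end{proof}

We turn to Theorem \ref{mainthm}. From here on all edges have the same weight $v>0$, except for those of switches that are off, and constants may depend on $v$. On a triangulation, it is enough to control one edge.

\begin{lmm}\label{spread}
Let $G$ be an infinite, locally finite triangulation of the plane. If $\delta_\infty(e)=0$ for one edge $e$, then $\phi^0_G=\phi^1_G$.
\end{lmm}

\begin{proof}
Let $xyz$ be a face, with $e=xy$ and $e'=xz$. Work under $\phi^0_{r,e}$. Consider the event that $yz$ is open and that all edges at $x$ other than $e$ and $e'$ are closed. By finite energy, its probability is bounded below by a positive number that does not depend on $r$. Given this event, the states $00$, $10$, $01$, $11$ of $(\omega_e,\omega_{e'})$ have probabilities proportional to $q$, $v$, $v$, $v^2$. The conditional covariance is therefore
\[
\frac{(q-1)v^2}{(q+2v+v^2)^2}>0.
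\]
By \eqref{totalcov}, $\cov(\omega_e,\omega_{e'})\ge c'$ for some $c'>0$ that does not depend on $r$. Apply Lemma \ref{transferstep} with $f=\omega_e$ and the edge $e'$, and let $r\to\infty$. This gives $\delta_\infty(e)\ge 4c'\delta_\infty(e')$. Thus the vanishing of $\delta_\infty$ passes from an edge to the other edges of both adjacent faces, and so to all edges.
\end{proof}

To \emph{subdivide} a triangular face means to place a new vertex in it and join this vertex to the three corners. Subdividing does not change the distances between old vertices. Consequently, if the new edges are given weight zero, then $\delta_r(e)$ is unchanged for every old edge $e$. We will use this remark without further comment.

\begin{lmm}\label{dellmm}
Almost surely, the Poisson--Delaunay triangulation has an edge $e$ with $\delta_\infty(e)=0$.
\end{lmm}

\begin{proof}
Let $\Pi$ be a Poisson process of intensity one, and let $G$ be its Delaunay triangulation. Recall that three points of $\Pi$ form a face if and only if the open disc bounded by their circumcircle contains no point of $\Pi$. Let $u_1,u_2,u_3$ be the cube roots of unity, and let $\eta>0$ be a small constant. For $z\in 6\zz^2$, let $Q_z:=z+[-3,3)^2$, and let $D_z$ be the disc of radius $\eta$ about $z$. Call $Q_z$ \emph{special} if $\Pi$ has exactly one point within distance $\eta$ of each $z+u_k$, at most one point in $D_z$, and no other point in $Q_z$. The first three points are the corners of the special square. The point in $D_z$, if there is one, is its center.

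The circle through $0$, $u_1$ and $u_2$ has center $-u_3$ and radius $1$. It stays within distance $2$ of the origin, and $u_3$ lies strictly outside it. The same holds for the other two pairs. By continuity, if $\eta$ is small enough, then the center of a special square forms a face with each pair of corners. So it has degree three. If there is no center, then the corners themselves form a face, because their circumcircle is close to the unit circle about $z$.

Let $\Pi^-$ be $\Pi$ with all centers removed, and let $G^-$ be its Delaunay triangulation. The faces of $G$ that are not incident to a center remain faces of $G^-$, and the corners of each special square form a face of $G^-$. Hence $G$ is obtained from $G^-$ by subdividing this face in each special square that has a center. Let $G^+$ be obtained by subdividing it in every special square, with the new vertex drawn at $z$, and let $S_z$ be the set of three new edges.

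Condition on $\Pi^-$ and on the set of special squares. Then $G^+$ is fixed, and the indicators $\ep_z$ that the special squares have centers are i.i.d.~Bernoulli variables with mean $\rho=\pi\eta^2/(1+\pi\eta^2)$. Thus the model on $G$ is the model on $G^+$ with random switches $S_z$, where $v^-_e=0$ and $v^+_e=v$.

Fix $r\ge 3$. Let $Y_z$ be the sum of $\delta_r(e)$ over the three edges at the center of $Q_z$, computed in $G$. Put $Y_z:=0$ if $Q_z$ is not special or has no center. Let $\Lambda$ be a square made of $L\times L$ of the squares $Q_z$. Let $E_z$ be the event that $Q_z$ is special and that all vertices of $G^+$ within graph distance $r$ of $S_z$ lie in $\Lambda$. On $E_z$, the value of $Y_z$ can be computed in the subgraph of $G^+$ induced by $\Lambda$. This subgraph is planar, and its expected number of vertices is at most $37L^2$. Applying Theorem \ref{genthm} conditionally and taking expectations, we get
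\[
\frac{1}{L^2}\sum_{z:\,Q_z\subseteq\Lambda}\ee(Y_z1_{E_z})\le\frac{C}{\sqrt{\log\log r}}.
\]
The construction is stationary under $6\zz^2$, and $G^+$ is locally finite. So the left side tends to $\ee(Y_0)$ as $L\to\infty$. Now let $r\to\infty$. We find that, almost surely, $\delta_\infty(e)=0$ for every edge at a center. Since the squares are independent, a center exists almost surely.
\end{proof}

\begin{lmm}\label{uiptlmm}
Almost surely, the UIPT has an edge $e$ with $\delta_\infty(e)=0$.
\end{lmm}

\begin{proof}
Let $\mt_n$ be the set of simple triangulations of the sphere with $n$ vertices, rooted at an oriented edge. Let $T_n$ be a uniform element of $\mt_n$. Then $T_n$ converges locally in distribution to the UIPT \cite{as}. By Tutte's formula \cite{tut}, with $t:=27/256$ and a constant $c_1>0$,
\begin{equation}\label{tutte}
|\mt_n|\sim c_1n^{-5/2}t^{-n}.
\end{equation}

An \emph{empty cell} is a region bounded by a cycle of length three, with exactly three interior vertices, such that these and the bounding cycle form the graph of an octahedron. A \emph{full cell} is obtained from an empty cell by subdividing the face formed by its three interior vertices. The new vertex is called a center.

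Two cycles of length three in a simple plane graph cannot cross. No cell contains another, because a cycle of length three in a cell, other than its boundary, encloses at most one vertex. If $n\ge 15$, two cells cannot cover the sphere. So in a large triangulation distinct cells have disjoint interiors. In particular, adding or removing a center neither creates nor destroys any other cell.

Fix $r\ge 3$, and let $\Delta(T)$ be the sum of $\delta_r(e)$ over all edges of $T$ that are incident to a center. Call $T$ \emph{well rooted} if its root edge is not incident to a center. For such $T$, let $T^-$ be the rooted triangulation obtained by removing all centers. A rooted map has no nontrivial automorphism. Hence the well rooted triangulations with a given $T^-$ correspond bijectively to the subsets of the set of cells of $T^-$. If each of them is given probability proportional to $t^{|T|}$, where $|T|$ is the number of vertices, then the cells are full independently, with probability $\rho=t/(1+t)$. Making all cells full gives a planar graph with at most $\frac43|T^-|$ vertices. By Theorem \ref{genthm} for this graph,
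\begin{equation}\label{fiber}
\sum_Tt^{|T|}\Delta(T)\le\frac{C|T^-|}{\sqrt{\log\log r}}\sum_Tt^{|T|},
\end{equation}
where both sums are over the well rooted $T$ with the given $T^-$.

Let $N$ be large, and sum \eqref{fiber} over all $T^-$ with $3N/4\le|T^-|\le 2N$. Every well rooted $T$ with $N\le|T|\le 2N$ occurs on the left, and every $T$ that occurs on the right has $3N/4\le|T|\le 3N$. At least half of the edges of a triangulation are not incident to a center, and $\Delta$ does not depend on the root. Using \eqref{tutte}, we obtain
\[
\sum_{n=N}^{2N}t^n|\mt_n|\,\ee(\Delta(T_n))\le\frac{CN}{\sqrt{\log\log r}}\sum_{n=N}^{2N}t^n|\mt_n|.
\]
So $\ee(\Delta(T_n))\le Cn/\sqrt{\log\log r}$ for some $n\in[N,2N]$. The root edge $e_0$ is uniform among the $3n-6$ edges of $T_n$. Letting $N\to\infty$ shows that on the UIPT,
\[
\ee\bigl(\delta_r(e_0)1_{\{e_0\text{ is incident to a center}\}}\bigr)\le\frac{C}{\sqrt{\log\log r}}.
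\]
Now let $r\to\infty$. It follows that, almost surely, $\delta_\infty(e)=0$ for every edge of the UIPT that is incident to a center.

It remains to show that a center exists. Fix $R\ge 1$, let $n$ be large, and let $\mathcal A$ be the set of $T\in\mt_n$ that have no center within distance $R+2$ of the root. Each $T\in\mathcal A$ has at least $R$ vertices within distance $R$ of the root, and so at least $R$ faces incident to such vertices. Replace one of these faces by a full cell. The result is an element of $\mt_{n+4}$ with exactly one center within distance $R+2$ of the root, because its other cells are cells of $T$. So $T$ and the chosen face can be recovered from the result. By \eqref{tutte},
\[
R|\mathcal A|\le|\mt_{n+4}|\le C|\mt_n|.
\]
Thus the UIPT has a center within distance $R+2$ of the root with probability at least $1-C/R$, and $R$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
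For the Poisson--Delaunay triangulation and the UIPT, the equality $\phi^0_G=\phi^1_G$ follows from Lemmas \ref{spread}, \ref{dellmm} and \ref{uiptlmm}. Both graphs are one-ended and have locally finite duals. Planar duality therefore maps the free and wired measures on $G$ with weight $v$ to the wired and free measures on the dual graph with weight $q/v$; see \cite{hjl} and \cite[Chapter 6]{gri}. This gives the equality on the duals.

For the last assertion, note that $\phi^0_{r,e}(\omega_e)$ and $\phi^1_{r,e}(\omega_e)$ are continuous nondecreasing functions of $v$. The first increases in $r$ and the second decreases. Hence $\phi^0_G(\omega_e)$ is left-continuous in $v$ and $\phi^1_G(\omega_e)$ is right-continuous. By dominated convergence, the same is true of their expected values at a typical edge. We have shown that these two expected values agree for every $v$, so their common value is continuous.
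\end{proof}

\end{document}
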